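# Sharp covering bounds from theta functions: unimodular lattices of every rank, and Minkowski's conjecture up to dimension 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z^n$ has the largest covering radius among unimodular lattices of rank $n$, for every $n$. The proof compares the weight of a determinant of Jacobi theta functions with its order at the cusp. We also prove that $\mathbb Z^n$ maximizes both the Gaussian mass and the covering radius among all stable lattices of rank $n\le24$. This gives Minkowski's conjecture on products of inhomogeneous linear forms for $n\le 24$; it was known for $n\le10$. Finally, we answer Elkies' question on lattices with long shadows.

## 1. Introduction

For a lattice $L\subset\mathbb R^n$, let $\det L$ be its covolume, $L^*$ its dual, and $\mu(L)=\max_t\operatorname{dist}(t,L)$ its covering radius. Let $F(L)$ be the mean of $\operatorname{dist}(t,L)^2$ over $\mathbb R^n/L$. For a lattice coset $S$, put
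$$\theta_S(y)=\sum_{x\in S}e^{-\pi y|x|^2}\qquad(y>0).$$
We call $L$ *unimodular* if $L=L^*$. We call it *stable* if $\det L=1$ and every nonzero sublattice has covolume at least $1$ in its span. Unimodular lattices are stable.

We consider three conjectures, each sharp for $\mathbb Z^n$.

- **(M)** (Minkowski.) If $\det L=1$ and $t\in\mathbb R^n$, some $x\in L$ satisfies $\prod_i|x_i-t_i|\le2^{-n}$.
- **(C)** If $L$ is stable, then $\mu(L)\le\sqrt n/2$.
- **(G)** If $L$ is stable, then $\theta_L(y)\le\theta_{\mathbb Z}(y)^n$ for all $y>0$.

### Previous results

Conjecture (M) was proved by Minkowski ($n=2$), Remak ($3$), Dyson ($4$), Skubenko ($5$), McMullen using work of Woods ($6$), Hans-Gill, Raka and Sehmi ($7,8$), and Kathuria and Raka ($9,10$). It was open for every $n>10$; see [AMP] for references. For a totally real field of degree $n$ and discriminant $D$, it predicts that the Euclidean minimum is at most $2^{-n}\sqrt D$. Bayer-Fluckiger [B] proved the bound $2^{-n}D$.

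Shapira and Weiss [SW] showed that (C) implies (M), and used this to reprove (M) for $n\le7$. For stable lattices of arbitrary rank, the known covering bounds are not sharp. Letwin, Reis and Rothvoss [LRR] obtain $\sqrt{2en/\pi}$. The announced simplex bound for isotropic constants [O], combined with [RS2, §6], gives about $0.64\sqrt n$. For unimodular $L$, Elkies [E1] proved the sharp distance bound at one point, namely half a characteristic vector.

Regev and Stephens-Davidowitz [RS2] posed (G) and proved it when $\max(y,1/y)\ge(n+2)/2\pi$. This covers all $y$ only for $n\le4$. Kominers [K] proved (G) for unimodular lattices of rank at most $32$.

### New results

**Theorem A.** Let $n$ be arbitrary and let $L\supseteq L^*$; for example, let $L$ be unimodular. Then
$$F(L)\le \frac n{12}\qquad\text{and}\qquad\mu(L)\le\frac{\sqrt n}2.$$
The second inequality is strict unless $L\cong\mathbb Z^n$.

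**Corollary A′.** Let $K$ be a totally real field of any degree $n$ and discriminant $D$. Suppose its different has a totally positive generator, as happens when the narrow class number is one. Then for every $t\in K\otimes\mathbb R$ there is $x\in\mathcal O_K$ with $|N(t-x)|\le2^{-n}\sqrt D$.

**Theorem B.** Conjectures (G), (C) and (M) hold for all $n\le24$. The inequalities in (G) and (C) are strict unless $L\cong\mathbb Z^n$. The inequality in (M) can be made strict unless $L$ is the image of $\mathbb Z^n$ under a diagonal matrix.

A vector $w$ of a unimodular lattice $L$ is *characteristic* if $\langle w,x\rangle\equiv|x|^2\pmod 2$ for all $x\in L$. Elkies [E2] asked whether the following holds and proved it for $k\le1$. Gaulter [G] proved it for $k=2,3$.

**Theorem C.** For every $k$ there is $N_k$ with the following property. If a unimodular lattice of rank $n$ has no vector of length $1$, and all its characteristic vectors satisfy $|w|^2\ge n-8k$, then $n\le N_k$.

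We also show that (G) implies (C) in every dimension. For general lattices, all three conjectures remain open when $n\ge25$.

### Methods and credit

Our starting point is the weight-sum formula of Li, Wang and Zhang [LWZ]. By comparing the weight of a determinant with its order at the cusp, they show that the generator weights of the weak Jacobi forms of an even lattice index $\Lambda$ sum to
$$\frac n2\,|\Lambda^*/\Lambda|-6\sum_{\gamma\in\Lambda^*/\Lambda}\min_{x\in\gamma}|x|^2 .$$
They use known coset minima to find weights. We go in the other direction. For $\Lambda=\sqrt p\,L$, the last sum is a multiple of a Riemann sum for $F(L)$. A nonzero determinant of small weight therefore bounds $F(L)$, and we find one by reducing modulo $p$. The resulting bound is closely related to the height inequality of de Jong and Shokrieh [dJS] for the abelian varieties $E\otimes L$, with $E$ an elliptic curve. We do not use that inequality.

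Theorems B and C do not use the determinant. They use the theta decomposition modulo $2L$, as in [RS1]. Theorem B also follows the local-maximum strategy of [SW, RS2]. Its new ingredient is that $\langle x,x^*\rangle$ is an integer for $x\in L$ and $x^*\in L^*$, so its fourth moment is at least its second.

### Results quoted

1. (Magazinov [M].) Every lattice satisfies $\mu(L)^2\le3F(L)$. Equality holds only if the Voronoi cell is a rectangular box.
2. ([RS2, §2].) The stable lattices of rank $n$ form a compact set, closed under duality. Suppose $L$ lies on the boundary of this set in the space of covolume-one lattices. Then $L$ has a primitive sublattice $L'\ne0,L$ such that $L'$ and the orthogonal projection $L/L'$ are stable. Moreover $\theta_L(y)\le\theta_{L'}(y)\theta_{L/L'}(y)$, with equality only if $L=L'\oplus L/L'$.
3. (Solan [S], strengthening [SW].) Every lattice of covolume one is mapped to a stable lattice by some positive diagonal matrix of determinant one.

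## 2. A determinant of Jacobi theta functions

**Proposition 2.1.** Let $L$ be even unimodular of rank $n$, and let $p>2^n$ be prime. For $\gamma\in L/pL$ put $N(\gamma)=\min_{x\in\gamma}|x|^2$. Then
$$p^{-n}\sum_\gamma N(\gamma)\le\frac{np^2}{12}.$$

*Proof.* Fix a basis of $L$. Write $x_1,\dots,x_n\in\mathbb Z$ for the coordinates of $x\in L$, and use dual coordinates for $z\in\mathbb C^n$, so that $\langle x,z\rangle=\sum x_iz_i$. With $\mathrm e(u)=e^{2\pi iu}$ and $q=\mathrm e(\tau)$, set
$$\Theta_\gamma(\tau,z)=\sum_{x\in\gamma}q^{|x|^2/2p}\,\mathrm e(\langle x,z\rangle).$$
Let $\alpha$ range over $\{0,\dots,p-1\}^n$, and define the $p^n\times p^n$ determinant
$$W(\tau)=\det\Big((2\pi i)^{-|\alpha|}\partial_z^\alpha\Theta_\gamma(\tau,0)\Big)_{\alpha,\gamma}
=\det\Big(\sum_{x\in\gamma}x^\alpha q^{|x|^2/2p}\Big)_{\alpha,\gamma}.$$

*Order at the cusp.* Let $S_\gamma$ be the set of shortest vectors in $\gamma$. Two distinct elements of $S_\gamma$ cannot be congruent modulo $2pL$, since their midpoint would be a shorter element of $\gamma$. Hence $1\le|S_\gamma|\le2^n<p$.

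Factor $q^{N(\gamma)/2p}$ out of column $\gamma$. The remaining determinant has constant term
$$\det\Big(\sum_{x\in S_\gamma}x^\alpha\Big)\equiv\det(\gamma^\alpha)\prod_\gamma|S_\gamma|\pmod p .$$
The matrix $(\gamma^\alpha)$ is the $n$th tensor power of the Vandermonde matrix of $\mathbb F_p$, so it is invertible. Thus $W\neq0$, and its order at the cusp is exactly $\sum_\gamma N(\gamma)/2p$.

*Weight.* Since $L$ is even, $\tau\mapsto\tau+1$ multiplies each column by a constant. For the vector $\Theta=(\Theta_\gamma)$, Poisson summation gives
$$\Theta(-1/\tau,z/\tau)=\tau^{n/2}\,\mathrm e\big(p\langle z,z\rangle/2\tau\big)\,S\,\Theta(\tau,z),$$
where $S$ is a constant unitary matrix. Differentiating at $z=0$,
$$(\partial^\alpha\Theta)(-1/\tau,0)=\tau^{n/2+|\alpha|}\,S\Big(\partial^\alpha\Theta(\tau,0)+\sum_{\beta\le\alpha,\ \beta\ne\alpha}c_{\alpha\beta}(\tau)\,\partial^\beta\Theta(\tau,0)\Big)$$
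with scalars $c_{\alpha\beta}(\tau)$. Our index set is closed under lowering coordinates, so the terms with $\beta\neq\alpha$ do not affect the determinant. Therefore $W$ is a modular form for $\mathrm{SL}_2(\mathbb Z)$, with a character, of weight
$$\sum_\alpha\Big(\frac n2+|\alpha|\Big)=\frac{np^{n+1}}2 .$$
The character has order dividing $12$. The valence formula for $W^{12}$ now gives $\sum_\gamma N(\gamma)/2p\le np^{n+1}/24$. ∎

### Proof of Theorem A

*Even unimodular lattices.* For $x\in\gamma$ we have $N(\gamma)/p^2=\operatorname{dist}(x/p,L)^2$. Letting $p\to\infty$ in Proposition 2.1 gives $F(L)\le n/12$.

*Odd unimodular lattices.* Let $U=L^{\oplus8j}$. Let $U_0$ be its even sublattice and $w$ a characteristic vector. Since $|w|^2\equiv\operatorname{rank}U\equiv0\pmod 8$, the lattice $U'=U_0\cup(U_0+w/2)$ is even unimodular.

Take $t$ uniform modulo $U_0$. Then
$$\operatorname{dist}(t,U')^2\ge\min\{\operatorname{dist}(t,U)^2,\ \operatorname{dist}(t-w/2,U)^2\}.$$
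Each term on the right is a sum of $8j$ independent variables with mean $F(L)$ and a variance $\sigma^2$ depending only on $L$. Hence
$$\frac{8jn}{12}\ge F(U')\ge8jF(L)-2\sigma\sqrt{8j}.$$
Divide by $8j$ and let $j\to\infty$.

*Lattices containing their dual.* We use Zarhin's quaternion trick. Put $d=[L:L^*]$, so that $\det L=d^{-1/2}$ and $d\langle L,L\rangle\subseteq\mathbb Z$. The four-square theorem and quaternion multiplication give an integer $4\times4$ matrix $Q$ with $Q^{\mathsf T}Q=(d-1)I$. Let
$$U=\{(x,Qx+u):x\in L^{\oplus4},\ u\in(L^*)^{\oplus4}\}\subseteq L^{\oplus8}.$$
The inner product of two elements of $U$ with first components $x,x'$ lies in $d\langle x,x'\rangle+\mathbb Z=\mathbb Z$. The index of $U$ in $L^{\oplus 8}$ is $d^4$, so $\det U=1$. Thus $U$ is unimodular, and $8F(L)=F(L^{\oplus8})\le F(U)\le8n/12$.

*Covering radius.* Magazinov's inequality gives $\mu(L)^2\le n/4$. If equality holds, the Voronoi cell is a box, so $L\cong\bigoplus a_i\mathbb Z$. The inclusion $L^*\subseteq L$ forces $a_i\le1$. Since $\mu(L)^2=\frac14\sum a_i^2$, all $a_i$ equal $1$. ∎

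### Proof of Corollary A′

Let $\delta$ be a totally positive generator of the different, so $N(\delta)=D$. The embedding $x\mapsto(\sigma_i(x)/\sqrt{\sigma_i(\delta)})_i$ makes $\mathcal O_K$ a unimodular lattice. By Theorem A, some $x\in\mathcal O_K$ has $\sum_i\sigma_i(t-x)^2/\sigma_i(\delta)\le n/4$. The AM–GM inequality gives $N(t-x)^2/D\le4^{-n}$. ∎

## 3. A doubling inequality

For a lattice $L\subset\mathbb R^n$ and $t\in\mathbb R^n$, put
$$g(y)=\frac{\theta_L(y)}{\theta_{\mathbb Z}(y)^n},\qquad h(y)=\frac{\theta_{L+t}(y)}{\theta_{\mathbb Z+1/2}(y)^n}.$$

**Lemma 3.1.** For all $y>0$ we have $g(y)h(y)\ge h(y/2)^2$.

*Proof.* The map $(x,x')\mapsto(x'+x,\,x'-x)$ doubles squared length. It is a bijection from $L\times(L+t)$ onto the pairs of elements of $L+t$ that are congruent modulo $2L$. By Cauchy–Schwarz,
$$\theta_L(y)\,\theta_{L+t}(y)=\sum_{c\in(L+t)/2L}\theta_c(y/2)^2\ \ge\ 2^{-n}\,\theta_{L+t}(y/2)^2 .$$
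For $L=\mathbb Z$ and $t=1/2$, the two classes $\pm\frac12+2\mathbb Z$ have equal mass, so equality holds. Divide by the $n$th power of that identity. ∎

**Proposition 3.2.** Suppose $\det L=1$ and $\theta_L(y)\le\theta_{\mathbb Z}(y)^n$ for all $y>0$. Then $\mu(L)\le\sqrt n/2$. The conclusion is strict if the hypothesis is strict at $y=1$.

*Proof.* Fix $t$. Since $g\le1$, Lemma 3.1 shows that $s_j=2^{-j}\log h(2^j)$ is nondecreasing in $j\in\mathbb Z$. If $g(1)<1$, then $s_0>s_{-1}$.

Poisson summation gives $h(y)=1+O(e^{-c/y})$ as $y\to0$, for some $c>0$. So $s_j\to0$ as $j\to-\infty$. As $j\to+\infty$, the shortest vectors dominate and
$$s_j\to\pi\big(n/4-\operatorname{dist}(t,L)^2\big).$$
This limit is therefore nonnegative, and it is positive if $g(1)<1$. ∎

### Proof of Theorem C

Let $L$ be as in the theorem, take $t=w/2$ with $w$ characteristic, and write $q=e^{-\pi y}$. By Hecke's theorem and the shadow formula ([E2]; see also [K, §§2–3]), there is a real polynomial $P$ with
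$$g(y)=P(u(y)),\qquad h(y)=P(-v(y)).$$
The functions $u,v$ do not depend on $L$ or $n$, and they satisfy $u\sim q$ and $v\sim2^{-12}q^{-2}$ as $y\to\infty$.

The least squared length in $L+w/2$ is thus $n/4-2\deg P$, so $\deg P\le k$. Since $L$ has no vectors of length $1$, we have $P(0)=1$ and $P'(0)=-2n$. Lemma 3.1 says
$$P(u(y))\,P(-v(y))\ge P(-v(y/2))^2\qquad(y>0).\tag{1}$$

Suppose that $n$ is unbounded for a fixed $k$. Divide each $P$ by the largest absolute value of its coefficients, which is at least $2n$, and pass to a convergent subsequence. The limit $P_\infty$ is a nonzero polynomial with $P_\infty(0)=0$. It satisfies (1), because (1) is homogeneous in $P$.

Let $d=\deg P_\infty$. As $y\to\infty$, the left side of (1) for $P_\infty$ is $O(q^{1-2d})$. The right side is asymptotic to a positive multiple of $q^{-2d}$. This is a contradiction. ∎

## 4. Stable lattices of rank at most 24

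### 4.1 Fourth cumulants

For a lattice $\Lambda\subset\mathbb R^n$, let $X$ be the random vector in $\sqrt{2\pi}\,\Lambda$ with probabilities proportional to $e^{-|X|^2/2}$. Put $M=\mathbb E\,XX^{\mathsf T}$ and
$$\kappa_{ijkl}=\mathbb E\,X_iX_jX_kX_l-M_{ij}M_{kl}-M_{ik}M_{jl}-M_{il}M_{jk}.$$
We regard $\kappa$ as a self-adjoint operator on symmetric matrices, with inner product $\operatorname{tr}(HH')$. Its quadratic form is
$$\kappa[H]=\operatorname{Var}(X^{\mathsf T}HX)-2\operatorname{tr}(HMHM).$$
The tensor is fully symmetric, so the trace of this operator is $T:=\sum_{i,j}\kappa_{ijij}=\kappa[I]$.

**Lemma 4.1.** (i) The operator $\kappa$ is positive semidefinite. (ii) The random vector $Y$ attached to $\Lambda^*$ has covariance $I-M$ and the same tensor $\kappa$.

*Proof.* Part (i) is essentially in [RS1]. Let $X'$ be an independent copy of $X$, and put $U_\pm=(X\pm X')/\sqrt2$. Let $c$ be the class of $X+X'$ modulo $2\sqrt{2\pi}\,\Lambda$. By the bijection in Lemma 3.1, $U_+$ and $U_-$ are independent and identically distributed given $c$. Expanding the quadratic forms gives
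$$\tfrac12\kappa[H]=\operatorname{Cov}(U_+^{\mathsf T}HU_+,\ U_-^{\mathsf T}HU_-)=\operatorname{Var}\big(\mathbb E[U_+^{\mathsf T}HU_+\mid c]\big)\ge0 .$$

For (ii), Poisson summation gives $\mathbb E\,e^{\langle z,X\rangle}=e^{|z|^2/2}\,\mathbb E\,e^{i\langle z,Y\rangle}$. Take logarithms and compare the terms of degrees two and four. ∎

### 4.2 Estimates in dimension one

For $y\ge1$, let $X$ be attached to $\sqrt y\,\mathbb Z$, and define
$$a=2\pi y,\qquad m=\mathbb EX^2,\qquad b=\frac{\mathbb EX^4}{m},\qquad\nu=m(1-m),\qquad\xi=\frac{b-3m}{1-m}.$$
The fourth cumulant of $X$ is $\xi\nu$.

**Lemma 4.2.**

(i) We have $a\le b\le a+0.007$, $\ m\le\min(\frac12,\,2ae^{-a/2})$, and $\xi>2$.

(ii) If $a\le10.5$, then $\varepsilon:=\frac12-m$ lies in $[0,0.4]$, and $\xi\le9.6+15\varepsilon^2$.

*Proof.* Put $q=e^{-a/2}\le e^{-\pi}$. Then
$$m=2aq\,\frac{1+4q^3+9q^8+\cdots}{1+2q+2q^4+\cdots},\qquad b=a\,\frac{1+16q^3+81q^8+\cdots}{1+4q^3+9q^8+\cdots}.$$
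Hence $0\le b-a\le12.01\,aq^3<0.007$ and $m\le2aq$. With $c=1.0004$, we also get
$$\frac{2a}{e^{a/2}+2}\le m\le\frac{2ca}{e^{a/2}+2}.\tag{2}$$
Lemma 4.1(ii) gives $m<1$, and $m=\frac12$ at $y=1$. Since $a\,dm/da=\frac12m(2+m-b)<0$, we have $m\le\frac12$. Also $\xi\ge b>2$. This proves (i).

Now let $a\le10.5$. By (2), $m>0.1$. The claimed bound on $\xi$ is equivalent to
$$b\le B(\varepsilon):=6.3+6.6\varepsilon+7.5\varepsilon^2+15\varepsilon^3 .$$
By (2), $a/2\le\log2+\log(ca-m)-\log m$. Bounding $\log(ca-m)$ by the tangent to the logarithm at a point $\lambda>0$ gives
$$\Big(\frac12-\frac c\lambda\Big)a\le\log(2\lambda)-1-\frac m\lambda-\log m .\tag{3}$$

For $0\le\varepsilon\le0.3$, take $\lambda=5.8$. Then (3) and (i) give
$$b\le6.291+0.527\varepsilon-3.054\log(1-2\varepsilon).$$
In this range $-\log(1-2\varepsilon)\le2\varepsilon+2\varepsilon^2+5.1\varepsilon^3$. The series has positive coefficients, so it suffices to check this at $\varepsilon=0.3$. Therefore
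$$B(\varepsilon)-b\ge0.009-0.035\varepsilon+1.2\varepsilon^2>0 .$$

For $0.3\le\varepsilon\le0.4$, take $\lambda=10$. Then (3) and (i) bound $b$ by a convex function of $\varepsilon$ whose endpoint values are less than $8.98$ and $10.73$. The convex function $B$ lies above its tangent at $0.3$, and that tangent has endpoint values $9.36$ and $10.875$. So $b\le B(\varepsilon)$ here too. ∎

### 4.3 There is no local maximum

On the space of all lattices in $\mathbb R^n$, of any covolume, define
$$R(\Lambda)=\log\theta_\Lambda(1)-n\log\theta_{\mathbb Z}\big((\det\Lambda)^{2/n}\big).$$
If $\det L=1$, then $R(\sqrt y\,L)=\log\big(\theta_L(y)/\theta_{\mathbb Z}(y)^n\big)$. Poisson summation gives $R(\Lambda^*)=R(\Lambda)$.

**Proposition 4.3.** Let $2\le n\le24$, let $L$ be stable, and let $y\ge1$. Then $\Lambda=\sqrt y\,L$ is not a local maximum of $R$.

*Proof.* Suppose it is. Let $X,M,\kappa,T$ belong to $\Lambda$, and let $a,m,b,\nu,\xi$ belong to $\sqrt y\,\mathbb Z$.

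For a symmetric matrix $H$, consider the path $e^{sH/2}\Lambda$. At $s=0$, the first two derivatives of the first term of $R$ are
$$-\tfrac12\operatorname{tr}(HM)\qquad\text{and}\qquad\tfrac14\kappa[H]+\tfrac12\operatorname{tr}(HMHM)-\tfrac12\operatorname{tr}(H^2M).$$
The same formulas in dimension one, with $H$ replaced by $(\operatorname{tr}H)/n$, apply to the factor $\log\theta_{\mathbb Z}$ in the second term. The first-order condition therefore gives $M=mI$. The second-order condition then gives
$$\kappa[H]\le2\nu\operatorname{tr}(H^2)+(\xi-2)\nu\,\frac{(\operatorname{tr}H)^2}n.\tag{4}$$
Taking $H=I$ yields
$$T\le n\xi\nu.\tag{5}$$

**Case 1: $a\le10.5$.** Let $\Pi$ be the orthogonal projection onto scalar matrices. Lemma 4.1(i) and (4) say that $0\preceq\kappa\preceq2\nu\,\mathrm{Id}+(\xi-2)\nu\,\Pi$. Multiplying by $\kappa$ and taking traces gives
$$\|\kappa\|^2:=\sum\kappa_{ijkl}^2\le\Big(2+\frac{\xi-2}n\Big)\nu T.\tag{6}$$

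Let $Y$ be attached to $\Lambda^*$ and independent of $X$. Since $\langle X,Y\rangle\in2\pi\mathbb Z$,
$$\mathbb E\langle X,Y\rangle^4\ge4\pi^2\,\mathbb E\langle X,Y\rangle^2=4\pi^2n\nu.\tag{7}$$
Put $J_{ijkl}=\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. By Lemma 4.1(ii), the fourth moment tensors of $X$ and $Y$ are $\kappa+m^2J$ and $\kappa+(1-m)^2J$. Using $\langle\kappa,J\rangle=3T$ and $\langle J,J\rangle=3n(n+2)$, we obtain
$$\mathbb E\langle X,Y\rangle^4=\|\kappa\|^2+3(1-2\nu)T+3n(n+2)\nu^2 .$$
Combine this with (5), (6) and (7), and divide by $n\nu$:
$$4\pi^2\le3\xi+\nu\Big(3n+6-4\xi+\frac{\xi(\xi-2)}n\Big).\tag{8}$$

Write $\nu=\frac14-\delta$, where $\delta=\varepsilon^2\in[0,0.16]$. The right side of (8) increases with $\xi$. By Lemma 4.2(ii), we may replace $\xi$ by $\xi_0=9.6+15\delta\le12$.

The function $3n+\xi_0(\xi_0-2)/n$ is convex in $n$. It is at most $66$ at $n=2$ and exceeds $72$ at $n=24$. So we may also replace $n$ by $24$, which gives
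$$4\pi^2\le E(\delta):=3\xi_0+\Big(\frac14-\delta\Big)\Big(78-4\xi_0+\frac{\xi_0(\xi_0-2)}{24}\Big).$$
Both factors in the product are positive, decreasing and convex on $[0,0.16]$, so $E$ is convex. But
$$E(0)=39.46,\qquad E(0.16)=39.15,\qquad 4\pi^2>39.47 .$$
This is a contradiction.

**Case 2: $a>10.5$.** Here $m\le2ae^{-a/2}<0.111$. Let $A$ be the least nonzero value of $|X|^2$. Stability gives $A\ge a$. By (5),
$$A\,nm=A\,\mathbb E|X|^2\le\mathbb E|X|^4=T+n(n+2)m^2\le nm\big(b+(n-1)m\big).$$
Thus $a\le A\le b+(n-1)m$.

Let $u$ be the unit vector along a shortest nonzero vector of $\Lambda$. Markov's inequality gives $\mathbb P(X=0)\ge1-nm/A$. Keeping only the two values $X=\pm\sqrt A\,u$, we find
$$\mathbb E\langle X,u\rangle^4\ge2A(A-nm)e^{-A/2}\ge m\,(A-nm)\,e^{-(A-a)/2}.$$
The last expression decreases in $A$ for $A\ge a$, because $a>nm+2$. Hence
$$\mathbb E\langle X,u\rangle^4\ge m\,(b-m)\,e^{-(b-a+(n-1)m)/2}.$$

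On the other hand, (4) with $H=uu^{\mathsf T}$ gives
$$\mathbb E\langle X,u\rangle^4\le3m^2+2\nu+\frac{(\xi-2)\nu}n=m\Big(2+m+\frac{b-m-2}n\Big).$$
Compare these two bounds and divide by $m(b-m)$. Since $(2+m)/(b-m)<0.204$, we get
$$e^{-0.0035-0.0555(n-1)}<0.204+\frac1n .$$
This fails for every $n$ in the range:

| range of $n$ | left side exceeds | right side is at most |
|---|---|---|
| $2\le n\le5$ | $0.79$ | $0.704$ |
| $6\le n\le15$ | $0.45$ | $0.371$ |
| $16\le n\le24$ | $0.277$ | $0.267$ |

This completes the proof. ∎

### 4.4 Proof of Theorem B

*Conjecture (G).* We use induction on $n$; the case $n=1$ is trivial. Consider $R(\sqrt y\,L)$ for stable $L$ and $y>0$. It vanishes when $L=\mathbb Z^n$. For $y\ge1$ we have $0\le\theta_L(y)-1\le e^{-\pi(y-1)}\theta_L(1)$. By compactness, $R(\sqrt y\,L)$ tends to $0$ uniformly in $L$ as $y\to\infty$. By duality the same holds as $y\to0$. So its supremum is nonnegative and is attained.

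It suffices to show that every maximizer $(L,y)$ has $L\cong\mathbb Z^n$. By duality, assume $y\ge1$. By Proposition 4.3, $L$ lies on the boundary of the set of stable lattices. Quoted result 2 and the induction hypothesis give
$$\theta_{\mathbb Z}(y)^n\le\theta_L(y)\le\theta_{L'}(y)\,\theta_{L/L'}(y)\le\theta_{\mathbb Z}(y)^n .$$
Equality holds throughout. Hence $L=L'\oplus L/L'$, and by induction $L\cong\mathbb Z^n$.

*Conjecture (C).* This follows from (G) and Proposition 3.2, including the strictness statement.

*Conjecture (M).* The assertion is invariant under diagonal matrices of determinant one. By Solan's theorem we may assume that $L$ is stable. For any $x\in L$ nearest to $t$, AM–GM and (C) give
$$\prod_i|x_i-t_i|\le\big(|x-t|^2/n\big)^{n/2}\le2^{-n}.$$
Suppose equality holds for every nearest $x$. Then $L\cong\mathbb Z^n$, and $t$ is the centre of a unit cube of $L$. By the equality case of AM–GM, all $2^n$ vertices of that cube lie in $t+\{\pm\frac12\}^n$. Hence $L=\mathbb Z^n$. ∎

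**Remark.** The number $24$ is the limit of inequality (8). At $y=1$, its right side is about $39.41$ for $n=24$ and about $40.13$ for $n=25$, while $4\pi^2\approx39.478$.
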